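\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pe}{\mathrm{Pe}}
\newcommand{\ep}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\s}{\mathsf{s}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\step}[2]{\smallskip\noindent #1. \textit{#2}:}

\begin{document}
\title[Phase separation for active Brownian particles]{Hydrodynamic limit and motility-induced phase separation for active Brownian particles with repulsive contact forces}
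\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that active Brownian discs with purely repulsive contact forces phase separate in a closed channel. At every mean density below close packing, in the limit of many particles, stiff contacts and strong activity, the stationary density takes only two values: zero and the close-packing density. Without activity it is constant. We first derive the hydrodynamic equation from the off-lattice particle system at positive volume fraction. It is a non-local cross-diffusion equation whose coefficients are the pressure and the self-diffusion coefficient of the passive system. This derivation needs no spectral gap or mixing estimate, and also applies in two- and three-dimensional domains. We then show that the jammed layer which forms at a wall cannot be eroded, so that it absorbs particles until the swim pressure vanishes.
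\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns $N$ active Brownian particles of size $\ep$, whose positions solve
\begin{equation}\label{eq:sde}
\mathrm dX_i=\pe\,\Theta_i\d t-D_e\nabla_iH_\ep(X)\d t+\sqrt{2D_e}\d B_i,\qquad H_\ep(X)=H(X/\ep).
\end{equation}
The orientations $\Theta_i$ are independent Brownian motions on the unit sphere $\Sp$ with generator $\Delta_\theta$, and the volume fraction stays positive as $\ep\to0$. The main example consists of discs $\mathcal D_i$ of unit diameter, centred at points $y_i$, whose energy is proportional to the overlapping area (\textit{cf.}~\cite{BvL}):
\begin{equation}\label{eq:overlap}
H=\gamma\Big(\sum_i|\mathcal D_i|-\Big|\bigcup_i\mathcal D_i\Big|\Big),\qquad
-\nabla_iH=\gamma\sum_{j\ne i}\ell_{ij}\frac{y_i-y_j}{|y_i-y_j|}.
\end{equation}
Here $\ell_{ij}$ is the length of the part of the Voronoi edge between $y_i$ and $y_j$ which lies inside the discs. The second formula is the divergence theorem on the part of $\mathcal D_i$ in the Voronoi cell of $y_i$ (\textit{cf.}~\cite{Csikos}). The forces are thus central and repulsive, and act only on contact. Hard discs correspond to $\gamma=\infty$.

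In simulations, repulsive active particles separate into a dilute gas and a dense phase \cite{FM,RHB}. This is called motility-induced phase separation \cite{CT}. To explain it, Bruna, Burger, Esposito and Schulz \cite{BBES} formally derived several equations for the density $f(t,x,\theta)$. One of them is
\begin{equation}\label{eq:BS}
\partial_tf+\pe\dv\big((1-\rho)f\theta\big)=D_e\dv\big((1-\rho)\nabla f+f\nabla\rho\big)+\Delta_\theta f,\qquad \rho=\int f\d\theta .
\end{equation}
Burger and Schulz \cite{BS} constructed its weak solutions and studied its constant stationary states; its regularity theory is developed in \cite{AS,Schulz}. We show that the equation which actually governs \eqref{eq:sde} is, with $\p=\int\theta f\d\theta$,
\begin{equation}\label{eq:hydro}
\partial_tf+\pe\dv\Big(d_sf\theta+(1-d_s)\frac{f\p}{\rho}\Big)=D_e\dv\Big(\rho d_s\nabla\frac f\rho+\frac f\rho\nabla P\Big)+\Delta_\theta f ,
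\end{equation}
where $P(\rho)$ and $d_s(\rho)$ are the pressure and self-diffusion coefficient of the passive system. The choice $P=\rho$, $d_s=1-\rho$ gives \eqref{eq:BS}, up to a term in $f\p$ which accounts for pushing. The choice $P=\rho+\phi\rho^2$, $d_s=1-\phi\rho$ gives the dilute hard-disc model of \cite{BBES}. We then use \eqref{eq:hydro} to prove that the invariant measure of the particle system is phase separated.

The closest rigorous results concern lattices. Hydrodynamic limits were obtained for an active lattice gas with stirring in \cite{KEBT}. For active exclusion processes they are due to Erignoux \cite{Erignoux} and to Mason, Erignoux, Jack and Bruna \cite{MEJB}, who use the non-gradient method of Varadhan and Quastel \cite{Varadhan2,Quastel}. Phase separation is then studied by linear stability analysis, computation of steady profiles, or simulation; see \cite{CEG} for a recent rigorous stability analysis of a kinetic model. Off the lattice, the total density of passive particles was treated by Varadhan \cite{Varadhan} in one dimension and, conditionally, by Uchiyama \cite{Uchiyama} in higher dimensions. Seo \cite{Seo} treats two species with zero-range interactions on a circle, and notes that the non-gradient method had not been extended to interacting diffusions. We know of no published proof of a hydrodynamic limit, or of phase separation, for \eqref{eq:sde}.

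Our derivation starts from the entropy estimate of \cite{GPV}. We take a two-scale limit, in the spirit of \cite{BMW}, of the logarithmic gradient of the $N$-particle density, and identify it through a cell problem for a single tagged particle. For phase separation, the guiding ideas come from physics: the absorption picture of \cite{RHB} and the balance between swim pressure and contact pressure of \cite{Solon}. The difficulty is that $P$ and $d_s$ are not explicit and that no Lyapunov functional is known. We replace the latter by a comparison argument in the mass coordinate.

We state the results in \S\ref{sec:main} and describe the strategy in \S\ref{sec:strategy}. \S\ref{sec:gibbs} treats the equilibrium objects, and \S\ref{sec:est} the uniform estimates and local equilibrium. The hydrodynamic limit is proved in \S\ref{sec:hydro}. \S\ref{sec:discs} estimates the coefficients for stiff discs, and phase separation is proved in \S\ref{sec:mips}. Appendix \ref{sec:app} contains an approximation lemma.

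\smallskip
\textbf{Notation:} We treat two geometries together. In the \emph{bulk}, $\EE=\RR^d$ and $k=d\in\{2,3\}$. In the \emph{channel}, $\EE=\RR\times(\RR/L\mathbb Z)$ with an integer $L\ge4$, and $k=1$, $d=2$. We write $|y|_k$ for the norm of the first $k$ coordinates and $B_R=\{|y|_k<R\}$. Let $\Omega=(0,1)^k$ and $\Upsilon=\Omega\times\Sp$, with $\int_\Sp\mathrm d\theta=1$. The particles move in the set $\Omega_\ep\subset\ep\EE$ of points whose first $k$ coordinates lie in $\overline\Omega$, and are normally reflected at its walls. Functions on $\Omega$ are regarded as functions on $\Omega_\ep$, so their gradients have $d$ components. We set
\[
n_\ep=\ep^{-d}|\Omega_\ep|,\qquad \pi^\ep_t=n_\ep^{-1}\sum_i\delta_{(X_i(t),\Theta_i(t))},
\]
regard $\pi^\ep_t$ as a measure on $\overline\Upsilon$, and assume $N/n_\ep\to\bar\rho>0$. Constants $C,c$ do not depend on $\ep$.

Locally finite configurations $\eta$ in $\EE$ carry the vague topology, and $\tau_y\eta$ is the translate of $\eta$ by $-y$. A function of $\eta$ is \emph{local} if it depends only on the points in some $B_R$. The class $\mathcal T$ consists of the bounded local functions $\chi$ which are smooth in the positions of the points and satisfy $\sup_{j,\eta}|\nabla_j\chi|<\infty$. The Palm measure $\nu^0$ of a translation-invariant law $\nu$ is defined by
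\[
E_\nu\sum_{y\in\eta}G\big(y,\tau_y(\eta\setminus y)\big)=\int\nu^0\big(G(y,\cdot)\big)\d y .
\]
Its total mass is the density of $\nu$. If the points are marked with orientations, $\nu^0$ also records the mark of the point at the origin.

\subsection{Main theorems}\label{sec:main}

\begin{definition}[Admissible energy]
We call $H$ \emph{admissible} if $H(\eta)=\int_\EE\Phi(\tau_y\eta)\d y$, where $\Phi(\emptyset)=0$ and
\begin{enumerate}
\item[(i)] $\Phi$ depends only on the points within distance $1$ of the origin, and is invariant under the isometries of $\EE$ fixing the origin;
\item[(ii)] $\Phi$ is $C^1$ where the points are distinct, and $|\Phi(\eta\cup y)-\Phi(\eta\cup y')|\le C|y-y'|$ for all $\eta,y,y'$.
\end{enumerate}
\end{definition}

The insertion energy $U(y,\eta)=H(\eta\cup y)-H(\eta)$ then has range at most $2$, and $U,\nabla_yU$ are bounded. The energy \eqref{eq:overlap} is admissible for every $\gamma$: take $\Phi=\gamma\int\zeta\,(\sum_i1_{\mathcal D_i}-1)_+\d y$, with $\zeta$ a smooth radial probability density of small support.

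The set $\mathcal G_z$ of \emph{Gibbs states} of activity $z$ consists of the translation-invariant laws satisfying the Georgii--Nguyen--Zessin equation
\begin{equation}\label{eq:GNZ}
\nu^0=z\,e^{-U(0,\cdot)}\nu .
\end{equation}
By Lemma \ref{lem:thermo}, the density $\rho$ of a Gibbs state determines its activity $\mathsf z(\rho)$ and its pressure $P(\rho)$. Its \emph{self-mobility} is the symmetric matrix given by the usual variational formula (\textit{cf.}~\cite{Spohn,Osada}),
\begin{equation}\label{eq:M}
\alpha\cdot\M(\nu)\alpha=\inf_{\chi\in\mathcal T}\nu^0\Big(\Big|\alpha-\sum_j\nabla_j\chi\Big|^2+\sum_j|\nabla_j\chi|^2\Big).
\end{equation}
We call $z$ \emph{regular} if all $\nu\in\mathcal G_z$ have the same self-mobility $\M(z)$. By symmetry, $\M(z)$ is then a scalar $\rho d_s$ in the bulk, and is diagonal in the channel. Small activities are regular, and in the channel all activities are regular, because $\mathcal G_z$ is then a singleton.

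Given $f\geq0$, we write $g=f/\rho$, $z=\mathsf z(\rho)$ and $\lambda=zg$.

\begin{definition}[Weak solution]\label{def:weak}
A function $f\ge0$ is a \emph{weak solution} of \eqref{eq:hydro} on $[0,T]$, with flux $\jj$, if $|\nabla\lambda|^2/\lambda+|\jj|^2/f$ is integrable on $(0,T)\times\Upsilon$ and the following hold. First, for all $\psi\in C_c^\infty([0,T)\times\overline\Upsilon)$,
\begin{equation}\label{eq:weak}
\int_0^T\!\!\int_\Upsilon\big(f(\partial_t\psi+\Delta_\theta\psi)+\jj\cdot\nabla\psi\big)+\int_\Upsilon f(0)\psi(0)=0 .
\end{equation}
Second, $\JJ:=\int\jj\d\theta=\pe\,\p-D_e\nabla P(\rho)$. Third, at almost every point where $z>0$ is regular,
\begin{equation}\label{eq:flux}
\jj=g\JJ+\M(z)\bb,\qquad \bb:=\pe\,g\,(\theta-\p/\rho)-D_e\nabla g,
\end{equation}
where $\nabla g:=(\nabla\lambda-g\nabla z)/z$.
\end{definition}

\begin{thm}[Hydrodynamic limit]\label{thm:hydro}
Let $H$ be admissible, $\pe\in\RR$ and $D_e,T>0$. Suppose that the initial law has relative entropy at most $CN$ with respect to the uniform law; this holds for the invariant measure of \eqref{eq:sde}. Then the laws of $\pi^\ep$ are tight in the space of weakly continuous measure-valued paths on $[0,T]$, and every limit point is concentrated on weak solutions of \eqref{eq:hydro}.
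\end{thm}

Our main result is the following. We denote by $\rho_*=2/\sqrt3$ the close-packing density of discs of unit diameter.

\begin{thm}[Phase separation]\label{thm:mips}
Consider the discs \eqref{eq:overlap} in the channel. Fix $\pe>0$, a mean density $\bar\rho\in(0,\rho_*)$ and $\delta>0$. There exists $D_0>0$, and for each $D_e\le D_0$ there exists $\gamma_0$, such that the following holds for all $\gamma\ge\gamma_0$. If $\rho$ is the spatial density of any limit in law of $\pi^\ep$ under the invariant measure of \eqref{eq:sde}, then
\[
E\int_0^1\min\big\{\rho(x),\,|\rho(x)-\rho_*|\big\}\d x\le\delta .
\]
In contrast, if $\pe=0$, then $\rho\equiv\bar\rho$ for all $D_e$ and $\gamma$.
\end{thm}

Since $\int\rho\d x=\bar\rho$, with high probability a fraction close to $\bar\rho/\rho_*$ of the channel is almost close packed, and nearly all the rest is almost empty. This holds however dilute the suspension is on average.

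\begin{rem}[Scope]
As in \cite{Erignoux}, we do not prove uniqueness of weak solutions, so Theorem \ref{thm:hydro} concerns limit points. Theorem \ref{thm:mips} holds for all of them. Its proof uses the walls, and the fact that the width $L$, though arbitrary, is fixed in units of the particle diameter. It does not determine the number or location of the dense domains. Admissibility requires the total force on a particle to be bounded, so pair potentials are covered only after a modification at large local particle numbers.
\end{rem}

\subsection{Strategy}\label{sec:strategy}

The mean velocity of particle $i$, given the configuration, is $v_i=\pe\,\Theta_i-D_ew_i$, where $w_i$ is the logarithmic gradient of the law relative to $e^{-H_\ep}$. The entropy estimate bounds $w_i$ in $L^2$. Integrating by parts in the position of one particle then shows that the local state is a Gibbs state with independent orientations. In the limit, the field $(v_i)$ is both curl-free and divergence-free on configuration space. We project it onto functions of the orientation of one particle, which turns these two conditions into the Euler--Lagrange equation of \eqref{eq:M}.

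For Theorem \ref{thm:mips}, label the material by the mass $s$ separating it from the left wall, and let $a(t,s)$ be the total swim force with which this mass pushes towards the wall. As $D_e\to0$, the function $e^ta$ becomes non-decreasing in time. It becomes constant in jammed material, because the self-mobility vanishes at close packing. We deduce that a jammed layer which pushes on the wall stays jammed for ever, while its force decays like $e^{-t}$. In a stationary state this forces $a\equiv0$. The swim pressure therefore vanishes, which excludes all intermediate densities.

\section{Gibbs States and the Cell Problem}\label{sec:gibbs}

We use the following standard facts \cite{Dereudre}. The set $\mathcal G_z$ is non-empty, and is a singleton for small $z$. Equation \eqref{eq:GNZ} is equivalent to the DLR equations: given the points outside a bounded set, the points inside have density proportional to $z^ne^{-H}/n!$. Iterating \eqref{eq:GNZ} bounds the $n$-point correlation function by $(z\sup e^{-U})^n$, so that $E_\nu e^{\eta(Q)}\le e^{Cz|Q|}$.

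\subsection{Thermodynamics}

Let $\mathcal Z_Q(z)=\sum_n\frac{z^n}{n!}\int_{Q^n}e^{-H}$. Since $U$ is bounded and of finite range, Jensen's inequality shows that imposing a boundary condition, or cutting $Q$ into pieces, changes $\log\mathcal Z_Q$ only by a surface term. Hence $\mathcal P(z)=\lim|Q|^{-1}\log\mathcal Z_Q(z)$ exists, and is the same along $Q=B_R$ and along linear images of $B_R$. For a $d\times d$ matrix $A$ whose last $d-k$ columns vanish, define
\[
\Sigma_A(\eta)=\Phi(\eta)\tr A+\sum_i\nabla_i\Phi(\eta)\cdot Ay_i .
\]

\begin{lemma}\label{lem:thermo}
The function $\mathcal P$ is strictly convex in $\log z$, and the density $\rho$ of any $\nu\in\mathcal G_z$ is a subgradient at $\log z$. Hence $z=\mathsf z(\rho)$ for a continuous non-decreasing function with $c\rho\le\mathsf z(\rho)\le C\rho$. With $P=\mathcal P\circ\mathsf z$, we have
\begin{equation}\label{eq:virial}
E_\nu\Sigma_A=(\rho-P(\rho))\tr A .
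\end{equation}
In the channel, $\mathcal G_z$ is a singleton for every $z$.
\end{lemma}

\begin{proof}
\step1{A variational inequality} For small $r$, the matrix $M=I+rA$ acts on $\EE$. Condition $\nu$ on the points outside $Q$. After the change of variables $y\mapsto My$, the ratio of $\mathcal Z_{MQ}(z')$ to the conditional partition function is a conditional expectation. Applying Jensen's inequality, dividing by $|Q|$ and letting $Q\uparrow\EE$, we get
\begin{equation}\label{eq:var}
\det M\;\mathcal P(z')\ge\mathcal P(z)+\rho\log\frac{z'\det M}{z}-e(M)+e(I),
\end{equation}
where $e(M)=\lim|Q|^{-1}E_\nu H(M(\eta\cap Q))=\det M\,E_\nu\Phi(M\eta)$. The case $r=0$ is the subgradient inequality. For $z'=z$ there is equality at $r=0$, and differentiating in $r$ gives \eqref{eq:virial}. The comparability of $z$ and $\rho$ follows from \eqref{eq:GNZ}.

\step2{Strict convexity} We use an inequality of Ginibre type \cite{Ginibre}. In a finite volume $Q$, let $n$ be the number of points and $\xi=n-z\int_Qe^{-U(y,\eta)}\d y$. The finite-volume form of \eqref{eq:GNZ} gives
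\[
E[G\xi]=zE\int_Qe^{-U(y,\eta)}\big(G(\eta\cup y)-G(\eta)\big)\d y .
\]
Thus $E\xi=0$, $E[n\xi]=En$ and $E\xi^2\le(1+Cz)En$. Consequently
\[
(z\partial_z)^2\log\mathcal Z_Q=\operatorname{Var}n\ge\frac{En}{1+Cz}\ge\frac{cz|Q|}{1+Cz}.
\]

\step3{The channel} Whatever the outside configuration, a slab of length $2$ is empty with probability at least $c(z)$. Two independent samples of two Gibbs states therefore have common empty slabs on both sides of any bounded set. Given the outermost such slabs in a large $B_R$, the two samples have the same law between them. Letting $R\to\infty$ shows that the states coincide.
\end{proof}

\subsection{The cell problem}

Fix $\nu\in\mathcal G_z$. A \emph{tagged field} $V=(V_0(\eta),V_1(y,\eta))$ assigns a vector in $\RR^d$ to a particle at the origin and to each other particle $y$. These fields form a Hilbert space $\mathcal H$ with norm
\[
\|V\|^2=\nu^0\Big(|V_0|^2+\sum_{y\in\eta}|V_1(y,\eta\setminus y)|^2\Big).
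\]
By \eqref{eq:GNZ}, this is equivalent to $E_\nu|V_0|^2+\int E_\nu|V_1(y,\cdot)|^2\d y$. For the latter norm, $T_xV=(V_0(\tau_x\eta),V_1(y-x,\tau_x\eta))$ defines a strongly continuous unitary group. We also write $T_xG=G\circ\tau_x$, and identify $\alpha\in\RR^d$ with the field $(\alpha,0)$.

Let $\mathcal W$ be the set of $G\in L^2(\nu)$ having a gradient $\D G=(\D_0G,\D_1G)\in\mathcal H$ in the following sense. The component $\D_0G$ is the $L^2(\nu)$-derivative of $T_xG$ at $x=0$, and $\D_1G(y,\eta)=\nabla_yG(\eta\cup y)$ in distributions, for $\nu$-a.e.~$\eta$. For $\chi\in\mathcal T$ we have $\D_0\chi=-\sum_j\nabla_j\chi$. Let $\mathcal K$ be the closure of $\D\mathcal T$, and $\mathsf Q$ the orthogonal projection onto $\mathcal K^\perp$. Then \eqref{eq:M} reads $\alpha\cdot\M\alpha=\|\mathsf Q\alpha\|^2$. The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}[Approximation by local functions]\label{lem:density}
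For all $G\in\mathcal W$ we have $\D G\in\mathcal K$.
\end{lemma}

We call $V\in\mathcal H$ \emph{closed} if, for all $u\in C_c^\infty(\EE;\RR^d)$, the function $\chi_u=\int u(x)\cdot T_xV_0\d x$ belongs to $\mathcal W$ and
\begin{equation}\label{eq:closed}
\D\chi_u=-\int\dv u(x)\,T_xV\d x .
\end{equation}

\begin{prop}\label{prop:cell}
Let $z$ be regular, and let $V\in\mathcal K^\perp$ be closed. Then, with $\alpha=E_\nu V_0$, we have $\nu^0(V_0)=\M\alpha$ and $\|V\|^2\ge\alpha\cdot\M\alpha$.
\end{prop}

\begin{proof}
Choose $u$ with $\dv u=\zeta_\ell-\zeta_{1/\ell}$, where $\zeta_{1/\ell}$ is an approximate identity and $\zeta_\ell$ is a smooth probability density spread over $B_\ell$. By \eqref{eq:closed} and the mean ergodic theorem, $\D\chi_u$ converges as $\ell\to\infty$ to $V$ minus its $T$-invariant part. The second component of an invariant field vanishes, since $E_\nu|V_1(y,\cdot)|^2$ is then both constant and integrable in $y$. By Lemma \ref{lem:density}, $V-(\Xi,0)\in\mathcal K$, where $\Xi$ is the conditional expectation of $V_0$ given the translation-invariant events. Hence, for $\beta\in\RR^d$,
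\[
\beta\cdot\nu^0(V_0)=\langle\mathsf Q\beta,V\rangle=\langle\mathsf Q\beta,(\Xi,0)\rangle .
\]

By the ergodic theorem, an invariant event $\mathcal A$ agrees almost surely with a tail event. Thus $\nu(\cdot|\mathcal A)\in\mathcal G_z$, and $1_{\mathcal A}\D\chi=\D(1_{\mathcal A}\chi)\in\mathcal K$ for $\chi\in\mathcal T$. So the restriction of $\mathsf Q\beta$ to $\mathcal A$ is the corresponding projection for $\nu(\cdot|\mathcal A)$. Regularity gives $\langle\mathsf Q\beta,1_{\mathcal A}\beta'\rangle=\nu(\mathcal A)\,\beta\cdot\M\beta'$. Approximating $\Xi$ by simple functions, we obtain $\nu^0(V_0)=\M\alpha$. Finally, $\alpha\cdot\M\alpha=\langle\mathsf Q\alpha,V\rangle\le(\alpha\cdot\M\alpha)^{1/2}\|V\|$.
\end{proof}

\section{Uniform Estimates and Local Equilibrium}\label{sec:est}

Let $F_t$ be the density of the process with respect to the uniform law on $(\Omega_\ep\times\Sp)^N$, and define
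\[
h=Fe^{H_\ep},\qquad w_i=\nabla_i\log h,\qquad v_i=\pe\,\Theta_i-D_ew_i,\qquad \Dv Y=e^{H_\ep}\sum_i\dv_i(e^{-H_\ep}Y_i).
\]
Then $\partial_tF+\sum_i\dv_i(Fv_i)=\sum_i\Delta_{\theta_i}F$, with no-flux conditions. For fixed $\ep$ this is a uniformly parabolic equation with bounded coefficients. So, for positive times, $h$ is positive, continuous and locally in $L^2_tH^1$, which justifies the integrations by parts below. There is a unique invariant measure.

\subsection{Uniform estimates}

Let $\eta_t$ be the configuration $\{X_i/\ep\}$, marked with the orientations. Let $\eta_{t,x}=\tau_{x/\ep}\eta_t$, and let $\eta^i$ be the configuration seen from particle $i$, with that particle removed.

\begin{lemma}\label{lem:est}
The invariant measure satisfies $\int F\log F\le CN$ and
\begin{equation}\label{eq:work}
E\sum_i|v_i|^2\le\pe\,E\sum_i\Theta_i\cdot v_i .
\end{equation}
Under the hypothesis of Theorem \ref{thm:hydro}, we have
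\begin{equation}\label{eq:entropy}
\sup_{t\le T}\int F_t\log F_t+\int_0^TE\sum_i|w_i|^2\d t\le CN .
\end{equation}
The laws of $\pi^\ep$ are tight, and at each fixed time their limits are almost surely absolutely continuous. For $x$ uniform in $\Omega_\ep$, the variables $\eta_{t,x}(B_R)$ are uniformly integrable as $\ep\to0$, uniformly in $t$.
\end{lemma}

\begin{proof}
\step1{Entropy} We have $|H_\ep|\le CN$ and
\[
\frac{\mathrm d}{\mathrm dt}\int F\log h=E\sum_i\big(w_i\cdot v_i-|\nabla_{\theta_i}\log h|^2\big).
\]
Young's inequality gives \eqref{eq:entropy}. For the invariant measure the left-hand side vanishes. This gives \eqref{eq:work}, and bounds the full Fisher information of $h$ by $CN$. By tensorisation, $\int F\log F$ is at most the sum over $i$ of the mean entropies of the law of particle $i$ given the others. That law has density proportional to $he^{-U}$. Since $U$ is bounded, the one-particle measure $e^{-U}$ satisfies a uniform logarithmic Sobolev inequality, by the Holley--Stroock perturbation lemma. Hence $\int F\log F\le CN$.

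\step2{Tightness} By Girsanov's theorem, the law of the process has entropy at most $CN$ relative to the stationary reversible process with $\pe=0$. Let $\psi$ be smooth on $\overline\Upsilon$ and satisfy the Neumann condition. For the reversible process, the increments of $\pi^\ep_t(\psi)$ are sums of increments of a forward and a backward martingale \cite{LZ}, whose brackets grow at rate at most $C/N$. So an oscillation larger than $r$ within a time $\delta$ has probability at most $C\delta^{-1}e^{-cNr^2/\delta}$. By the entropy inequality, its probability for the true process is at most $C\delta/r^2+o(1)$.

\step3{Integrability} Divide $\Omega_\ep$ into cells of size of order $\ep$, with occupation numbers $n_l$. Comparison with a Poisson process shows that, under the uniform law and for each $\beta>0$,
\[
\lim_{K\to\infty}\limsup_{\ep\to0}N^{-1}\log E\exp\Big(\beta\sum_ln_l1_{n_l>K}\Big)=0 .
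\]
The entropy inequality with $\beta\to\infty$ gives uniform integrability. Next, fix a partition of $\Upsilon$ into $l$ cells, and let $\mathcal I$ be the relative entropy of the empirical frequencies. Under the uniform law, $Ee^{N\mathcal I}\le(N+1)^l$. For the true process, therefore, $\limsup E\mathcal I\le C$ independently of the partition. This gives absolute continuity of the limits.
\end{proof}

From now on, $\Gamma$ denotes a finite product of bounded continuous functions of $\pi^\ep_{t_1},\dots,\pi^\ep_{t_l}$.

\begin{lemma}[Integration by parts]\label{lem:ibp}
Let the fields $Y_i$ be bounded uniformly in $i,t,\ep$ and tangent to the walls, with $\Dv Y\in L^\infty$ for each $\ep$. Then
\begin{equation}\label{eq:ibp}
n_\ep^{-1}\int_0^TE\Big[\Gamma\Big(\sum_iY_i\cdot w_i+\Dv Y\Big)\Big]\d t\to0 .
\end{equation}
If $\Psi^\ep$ is smooth, satisfies the Neumann condition, and $|\nabla_i\Psi^\ep|+|\nabla_{\theta_i}\Psi^\ep|\le C/N$, then
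\begin{equation}\label{eq:ito}
E\Big[\Gamma\Big(\Psi^\ep\big|_0^T-\int_0^T\Big(\partial_t\Psi^\ep+\sum_i\big(\Delta_{\theta_i}\Psi^\ep+v_i\cdot\nabla_i\Psi^\ep\big)\Big)\d t\Big)\Big]\to0 .
\end{equation}
\end{lemma}

\begin{proof}
By the Markov property, the expectation of $\Gamma$ given the state at time $t$ is a product $u_-u_+$. The two bounded factors come from the past and from the future. Between consecutive $t_j$, the function $u_-F$ solves the forward equation and $u_+$ the backward equation. Hence
\[
\pm\frac{\mathrm d}{\mathrm dt}\int u_\pm^2F\ge2D_e\int\sum_i|\nabla_iu_\pm|^2F,\qquad\text{so}\qquad\int_0^TE\sum_i|\nabla_i(u_-u_+)|^2\d t\le C_\Gamma .
\]
The expectation in \eqref{eq:ibp} equals $-E\sum_iY_i\cdot\nabla_i(u_-u_+)$, whose time integral is $O(\sqrt N)$. For \eqref{eq:ito}, apply It\^o's formula, whose martingale has variance $O(1/N)$, and then \eqref{eq:ibp} with $Y_i=n_\ep\nabla_i\Psi^\ep$.
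\end{proof}

\subsection{Local equilibrium}

We fix a subsequence along which the law of $\pi^\ep$ converges to $\mathbb Q$, and define the finite measures
\[
\mathsf C_\ep(G)=n_\ep^{-1}\int_0^TE\sum_iG(\pi^\ep,t,X_i,\Theta_i,\eta^i)\d t .
\]

\begin{prop}\label{prop:loceq}
Along a further subsequence, $\mathsf C_\ep$ converges weakly to $\mathsf C=\mathbb Q(\mathrm d\pi)\d t\d x\,\nu^0_{t,x}$. Here $\nu_{t,x}$, which depends on $\pi$, is a Gibbs state of density $\rho(t,x)$ with independent marks of density $g(t,x,\cdot)$. In particular,
\begin{equation}\label{eq:GNZmarked}
\nu_{t,x}^0(\mathrm d\theta,\mathrm d\eta)=\lambda(t,x,\theta)\,e^{-U(0,\eta)}\d\theta\,\nu_{t,x}(\mathrm d\eta).
\end{equation}
\end{prop}

\begin{proof}
\step1{Empirical fields} Let $t$ be uniform on $[0,T]$. Let $\mathcal R^\ep$ be the random probability measure given by the law of $(x,\eta_{t,x})$ for $x$ uniform in $\Omega_\ep$, with $x$ then projected to $\overline\Omega$. Along a subsequence, $(\pi^\ep,t,\mathcal R^\ep)$ converges in law to $(\pi,t,\mathrm dx\,\mathcal R_x)$, with $\mathcal R_x$ translation invariant.

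For continuous $\varphi$, bounded continuous local $G$, and a smooth probability density $\zeta$ of compact support,
\[
n_\ep^{-1}\sum_i\varphi(X_i)G(\Theta_i,\eta^i)=\int\varphi(x)\sum_{(y,\theta)\in\eta}\zeta(y)G\big(\theta,\tau_y(\eta\setminus y)\big)\d\mathcal R^\ep+o(1).
\]
By uniform integrability, $n_\ep^{-1}\sum_i\delta_{(X_i,\Theta_i,\eta^i)}$ therefore converges, jointly in law, to $\mathrm dx\,\mathcal R^0_x$.

\step2{Moving one particle} Let $\varphi\in C_c^\infty(\Upsilon)$, and let $G(\eta)$ be bounded, continuous and local. Let $\Lambda$ be a bounded Lipschitz function of $t$ and of finitely many integrals of bounded continuous local functions against $\mathcal R^\ep$. Denote by $\Lambda^i$ and $G^i(x)$ the values of $\Lambda$ and $G(\eta_{t,x})$ after removal of particle $i$.

Let $r$ be a random vector whose first $k$ coordinates have a smooth even density $\zeta_\delta$, supported in a ball of radius $\delta$. In the channel, its last coordinate is uniform on $[0,\ep L]$. Define
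\[
Y_i=e^{U(0,\eta^i)}\Lambda^i\varphi(X_i,\Theta_i)\,E_r\Big[r\int_0^1G^i(X_i+\sigma r)\d\sigma\Big].
\]
Then $|Y_i|\le C(\delta+\ep)$. Since $e^{-H_\ep}e^{U(0,\eta^i)}\Lambda^i$ does not depend on $X_i$,
\[
\Dv Y=\sum_ie^{U(0,\eta^i)}\Lambda^i\varphi(X_i,\Theta_i)\big(E_rG^i(X_i+r)-G(\eta^i)\big)+O\big(N(\delta+\ep)\big).
\]
For fixed $\delta$, removing one particle changes $\Lambda$ and the average over $r$ by $O(1/N)$. We apply \eqref{eq:ibp} with $\Gamma=1$, use \eqref{eq:entropy}, and let $\ep\to0$. This gives
\[
\Big|E\Big[\Lambda\int_\Omega\mathcal R_x^0\Big(e^{U}\varphi\,\big(G-(\zeta_\delta*\mathcal R_\cdot(G))(x)\big)\Big)\d x\Big]\Big|\le C\delta .
\]

\step3{Conclusion} We let $\delta\to0$, and let $\Lambda,\varphi,G$ run through countable determining families. Almost surely, for a.e.~$x$, the measure $e^U\mathcal R^0_x$ is then the product of its $\theta$-marginal $\tilde\lambda\d\theta$ and $\mathcal R_x$. This is the marked form of \eqref{eq:GNZ}. Thus $\mathcal R_x$ is a Gibbs state of activity $\int\tilde\lambda\d\theta$, with independent marks of density proportional to $\tilde\lambda$. Its intensity is $f(t,x,\cdot)$, so $\tilde\lambda=\mathsf z(\rho)g=\lambda$ by Lemma \ref{lem:thermo}. As $\lambda$ depends only on $\pi$, the average $\nu_{t,x}=E[\mathcal R_x|\pi,t]$ satisfies the same linear equation.
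\end{proof}

\section{Proof of the Hydrodynamic Limit}\label{sec:hydro}

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
By \eqref{eq:entropy}, the vector measures obtained by inserting $w_i$ in the definition of $\mathsf C_\ep$ are bounded on $G$ by $C\,\mathsf C_\ep(G^2)^{1/2}$. Along a subsequence they converge weakly to $w\,\mathsf C$, with $w\in L^2(\mathsf C)$. We write $\nu=\nu_{t,x}$ and define
\[
v=\pe\,\theta-D_ew,\qquad\jj=\lambda\,E_\nu\big[e^{-U(0,\cdot)}v(\theta,\cdot)\big].
\]
By Jensen's inequality, $|\jj|^2/f$ is integrable. Since $\Gamma$ is arbitrary, the identities below hold $\mathbb Q$-almost surely.

\step1{Continuity equation and gradient of $\lambda$} Taking $\Psi^\ep=\pi^\ep_t(\psi)$ in \eqref{eq:ito} gives \eqref{eq:weak} when $\psi$ satisfies the Neumann condition. As $\jj$ is integrable, the general case follows by approximation. Next, take $Y_i=e^{U(0,\eta^i)}\varphi(t,X_i,\Theta_i)$ in \eqref{eq:ibp}, with $\varphi$ a compactly supported vector field. Then $\Dv Y=\sum_ie^{U(0,\eta^i)}\dv\varphi$, and \eqref{eq:GNZmarked} gives
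\begin{equation}\label{eq:gradlambda}
\nabla\lambda=\lambda\,E_\nu w(\theta,\cdot).
\end{equation}
Hence $|\nabla\lambda|^2/\lambda$ is integrable.

\step2{Total flux} Take $Y_i=\varphi(t,X_i)$. We have $\varphi(X_i)=\varphi(x)+\ep\nabla\varphi(x)y_i+O(\ep^2)$,where $y_i$ is the position of particle $i$ in $\eta_{t,x}$. Also $\sum_i\nabla_i\Phi(\eta_{t,x})=-\ep\nabla_x\big(\Phi(\eta_{t,x})\big)$. Integrating by parts in $x$, we find
\[
n_\ep^{-1}\sum_i\varphi(t,X_i)\cdot\nabla_iH_\ep=\int\Sigma_{\nabla\varphi(t,x)}(\eta)\d\mathcal R^\ep+O(\ep).
\]
The integrand is continuous at simple configurations and bounded by $C\eta(B_1)$, so we may pass to the limit. By \eqref{eq:ibp} and \eqref{eq:virial}, $\nu^0(w)=\nabla P(\rho)$. This is the formula for $\JJ$.

\step3{Local identities} Let $Y(y,\theta,\eta)$ be bounded, continuous, local in $\eta$ and compactly supported in $y$. For the points of a configuration, write $Y_i=Y(y_i,\theta_i,\eta\setminus y_i)$ and $w_i=w(\theta_i,\tau_{y_i}(\eta\setminus y_i))$, and define $v_i$ likewise. For $\varphi\in C_c^\infty((0,T)\times\Omega)$, consider the $N$-particle field
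\[
Y_i^\ep=\int_\EE\varphi(t,\ep y)\,Y_i(\tau_y\eta_t)\d y=\varphi(t,X_i)\int_\EE Y(y,\Theta_i,\tau_{-y}\eta^i)\d y+O(\ep).
\]
By the definition of the Palm measure,
\[
n_\ep^{-1}\int_0^TE\Big[\Gamma\sum_iY_i^\ep\cdot w_i\Big]\d t\to E\Big[\Gamma\int_0^T\!\!\int_\Omega\varphi\,E_\nu\sum_iY_i\cdot w_i\d x\d t\Big],
\]
and the same holds with $v_i$ in place of $w_i$.

If $\sum_i\dv_i(e^{-H}Y_i)=0$, then $\Dv Y^\ep=0$. So \eqref{eq:ibp} gives, for a.e.~$(t,x)$,
\begin{equation}\label{eq:curl}
E_\nu\sum_iY_i\cdot w_i=0 .
\end{equation}
Suppose instead that $Y_i=\nabla_i\Psi$, where $\Psi$ is a bounded smooth local function with $\sum_i|\nabla_{\theta_i}\Psi|+|\Delta_{\theta_i}\Psi|$ bounded. Let $\Psi^\ep$ be the average of $\ep\varphi(t,x)\Psi(\eta_{t,x})$ over $x\in\Omega_\ep$. Then $n_\ep\nabla_i\Psi^\ep=Y_i^\ep$, and all other terms in \eqref{eq:ito} are $O(\ep)$. Hence, for a.e.~$(t,x)$,
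\begin{equation}\label{eq:div}
E_\nu\sum_i\nabla_i\Psi\cdot v_i=0 .
\end{equation}
Each test object below is a limit of members of a fixed countable family, with pointwise convergence of first derivatives and uniform bounds. We may therefore use one exceptional null set for all of them.

\step4{The tagged field} Fix a point $(\pi,t,x)$ outside this set, at which $z>0$ is regular. Let $\phi$ be a smooth function on $\Sp$ with $\int\phi g\d\theta=0$. Give the particle at the origin the index $0$, and let $E_\theta$ be the expectation over all the marks. Define a tagged field by
\[
V_j=E_\theta[\phi(\theta_0)v_j],\qquad j\in\{0\}\cup\eta .
\]
The functions $\phi(\theta_j)$ are orthogonal. By translation invariance, which exchanges the roles of $0$ and $j$, and by Bessel's inequality,
\begin{equation}\label{eq:bessel}
\|V\|^2=\nu^0\Big(\sum_j\big|E_\theta[\phi(\theta_j)v_0]\big|^2\Big)\le\nu^0(|v|^2)\int\phi^2g\d\theta .
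\end{equation}
The part of $V$ coming from $\pe\,\theta$ is a constant field, and constant fields are closed.

We claim that $V$ is closed. Let $u\in C_c^\infty(\EE;\RR^d)$ and $\psi\in C_c^\infty(\EE)$, and fix a coordinate direction $e_b$. Let $G\in\mathcal T$ vanish whenever the supports of $u$ and $\psi$ contain too many points. Set $c_{ij}=e^{H(\eta)-H(\eta\setminus\{y_i,y_j\})}\phi(\theta_i)G(\eta\setminus\{y_i,y_j\})$. The two fields
\begin{align*}
Y_i&=e^{U(y_i,\eta\setminus y_i)}\phi(\theta_i)G(\eta\setminus y_i)\,(\partial_bu-e_b\dv u)(y_i),\\
Y_i&=\sum_{j\ne i}\big(c_{ij}\,u(y_i)\,\partial_b\psi(y_j)-c_{ji}\dv u(y_j)\,\psi(y_i)\,e_b\big)
\end{align*}
are bounded and satisfy $\sum_i\dv_i(e^{-H}Y_i)=0$. We insert them in \eqref{eq:curl} and apply \eqref{eq:GNZmarked}, once for the first field and twice for the second. Since $G$ is arbitrary, we obtain, $\nu$-almost surely,
\begin{align*}
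\int\partial_bu\cdot T_xV_0\d x&=\int\dv u\;e_b\cdot T_xV_0\d x,\\
\int\chi_u(\eta\cup y)\,\partial_b\psi(y)\d y&=\iint\psi(y)\dv u(x)\;e_b\cdot(T_xV)_1(y,\eta)\d x\d y .
\end{align*}
These are the two components of \eqref{eq:closed}.

Next, take $\Psi=\sum_i\psi(y_i)\phi(\theta_i)G(\eta\setminus y_i)$ in \eqref{eq:div}. By the definition of the Palm measure, the result is $\langle V,\D\int\psi(x)T_{-x}G\d x\rangle=0$. Removing the cut-off on the number of points, and letting $\psi$ tend to a Dirac mass, we get $V\in\mathcal K^\perp$.

\step5{Conclusion} We have $\nu^0(V_0)=\int\phi\,\jj\d\theta$ and, by \eqref{eq:gradlambda}, $E_\nu V_0=\int\phi\,\bb\d\theta$. Proposition \ref{prop:cell} shows that $\int\phi\,(\jj-\M\bb)\d\theta=0$ for every $\phi$ with $\int\phi g\d\theta=0$. Hence $\jj-\M\bb$ is a constant vector times $g$. As $\int\bb\d\theta=0$, this vector is $\JJ$, which proves \eqref{eq:flux}.
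\end{proof}

We record the form that the result takes for the invariant measure in the channel. A limit point is then a time-stationary process, which we extend to $t\in\RR$. Write $m=\M_{11}$, let $p$ and $J$ be the longitudinal components of $\p$ and $\JJ$, and set
\[
q=p/\rho,\qquad\Pi=D_eP(\rho),\qquad\varsigma=\int\cos^2\theta\,g\d\theta-q^2\ge0 .
\]
Testing \eqref{eq:weak} against $1$ and $\cos\theta$ gives, with zero flux at both walls,
\begin{equation}\label{eq:1d}
\begin{aligned}
\rho_t+J_x&=0,&\qquad J&=\pe\,p-\Pi_x,\\
p_t+S_x&=-p,&\qquad S&=qJ+K,\qquad K=m\,(\pe\,\varsigma-D_eq_x).
\end{aligned}
\end{equation}
At a.e.~point, $\rho$ is the density of the unique Gibbs state of activity $z$. Moreover $m\le\rho$, by the choice $\chi=0$ in \eqref{eq:M}.

\begin{lemma}[Dissipation]\label{lem:diss}
Let $\mathcal I(t)=\int_0^1(J^2/\rho+K^2/m)\d x$. Then
\[
E\,\mathcal I\le\pe\,E\int_0^1S\d x\le2\pe^2\bar\rho .
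\]
\end{lemma}

\begin{proof}
By \eqref{eq:work} and lower semicontinuity, $\mathsf C(|v|^2)\le\pe\,\mathsf C(\theta\cdot v)$. Let $\phi$ run through an orthonormal basis of the centred functions in $L^2(g)$. Bessel's inequality, the identity in \eqref{eq:bessel} and Proposition \ref{prop:cell} give
\[
\nu^0(|v|^2)\ge\frac{|\JJ|^2}{\rho}+\int\frac{\bb\cdot\M\bb}{g}\d\theta .
\]
The matrix $\M$ is diagonal, and gradients have no transverse component. So the transverse part of the right-hand side equals the transverse part of $\pe\,\nu^0(\theta\cdot v)=\pe\int\theta\cdot\jj\d\theta$. We cancel these parts and note that $K^2/m\le m\int(\bb_1^2/g)\d\theta$. This proves the first inequality. The second follows from the first, since $\int|S|\d x\le(2\bar\rho\,\mathcal I)^{1/2}$.
\end{proof}

\section{The Coefficients for Stiff Discs}\label{sec:discs}

From now on, we consider the discs \eqref{eq:overlap} in the channel, and view $\rho$ and $m$ as functions of $z$. The constants $C,c$ are also independent of $\gamma$ and $D_e$. Here $U\ge0$. By \eqref{eq:overlap}, the energy does not increase along a motion in which no two overlapping discs approach each other.

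\begin{prop}\label{prop:coeff}
The following statements hold.
\begin{enumerate}
\item[(i)] We have $\rho\le\mathcal P\le z$. As $z\to\infty$, uniformly in $\gamma$, $\mathcal P\to\infty$ and $\liminf\rho\ge\rho_*$.
\item[(ii)] For each $R$, there is $c_R>0$ such that $m\ge c_R$ for all $\gamma$ and $|\log z|\le R$.
\item[(iii)] For each $\delta>0$, there is $\delta'>0$ with the following property. For each $R$, all sufficiently large $\gamma$ and all $z\le R$, we have $\rho\le\rho_*+\delta$, and $m\le\delta$ whenever $\rho\ge\rho_*-\delta'$.
\end{enumerate}
\end{prop}

\begin{proof}
\step1{Pressure} Since $H\ge0$, we have $\mathcal P\le z$. A longitudinal dilation $M$ satisfies $e(M)\le e(I)$, so \eqref{eq:var} gives $\rho\le\mathcal P$. As $L$ is an integer, the triangular lattice fits in the channel, as a stack of rings of $L$ discs. Stretch it longitudinally by a factor $1+r$, and give the discs of each ring distinct longitudinal displacements in $[0,r/4]$. All distances are then greater than $1$, uniformly. Restricting $\mathcal Z_Q$ to a neighbourhood of this configuration yields
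\[
\frac{\rho_*}{1+r}\log(c_rz)\le\mathcal P(z)\le\mathcal P(1)+\rho\log z\le1+\rho\log z ,
\]
which proves (i).

\step2{Positivity of the mobility} We adapt the exchange argument of Spohn \cite{Spohn}; see also \cite{Osada}. Number the particles by their longitudinal coordinate $y^1$, the tagged one being $y_0$. For $\chi\in\mathcal T$, let $\Psi=y_0^1+\chi(\tau_{y_0}\eta)$. Its gradient in all particle positions is the field $e_1+\D\chi$. Let $\Delta\Psi$ be the change in $\Psi$ when $y_0$ and $y_1$ are exchanged. The Palm measure is invariant under the shift to the next particle, so $\nu^0(\Delta\Psi)=\nu^0(y_1^1)=1/L$.

Let $n\ge1$ be the first index with $y_{n+1}^1-y_n^1\ge14$. We perform the exchange along the following path.
\begin{enumerate}
\item[(a)] Simultaneously translate $y_0$ by $4e_1$, $y_1$ by $8e_1$, and $y_2,\dots,y_n$ by $12e_1$.
\item[(b)] Translate particle $1$ by an integer vector $l$, first transversally and then longitudinally, into $y_0+[1,2)\times[0,1)$.
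\item[(c)] Rotate particles $0$ and $1$ by the angle $\pi$ about their midpoint.
\item[(d)] Undo (b) and (a), with the roles of these two particles exchanged.
\end{enumerate}
The energy does not increase in (a), and particles $0$ and $1$ overlap nothing in (b) and (c), since $L\ge4$. So the energy never exceeds its initial value. Let $\mathcal A_{n,l}$ be the event fixing $n$ and $l$. On it, the map at each instant preserves Lebesgue measure in $(y_0,\dots,y_n)$, commutes with translations, and is at most two-to-one on tagged configurations. By \eqref{eq:GNZ}, it therefore sends $1_{\mathcal A_{n,l}}\nu^0$ to a measure bounded by $2\nu^0$. The path has length at most $C(\sqrt n+|l|)$. Hence
\[
\frac1L\le C\sum_{n,l}(\sqrt n+|l|)\,\nu^0(\mathcal A_{n,l})^{1/2}\,\|e_1+\D\chi\| .
\]
Given the outside configuration, a slab of length $14$ is empty with probability at least $e^{-14Lz}$, and non-empty with probability at least $12Lz/(1+12Lz)$. Also $\nu^0\le z\nu$ and $E_\nu e^{\eta(Q)}\le e^{2z|Q|}$. Thus $\nu^0(\mathcal A_{n,l})$ decays exponentially in $n+|l|$, uniformly for $|\log z|\le R$ and all $\gamma$. This proves (ii).

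\step3{Caging} Let $\gamma\to\infty$ with $z\le R$. The Gibbs states are tight, and local particle numbers have bounded moments. By \eqref{eq:GNZ}, every limit is a translation-invariant law of hard-disc packings. We lift the packings to the plane. Each Voronoi cell has area at least $1/\rho_*$, with equality only for the circumscribed regular hexagon \cite{FT}, and the Palm mean of this area is at most $1/\rho$. So the density is at most $\rho_*$, and a law of density $\rho_*$ is carried by triangular lattices. This gives the first part of (iii).

Choose $r<r'$ such that $[r,r']$ contains no distance of the triangular lattice. Let $n_r$ be the number of lattice points within distance $r$ of a given one, itself included. Let $\vartheta$ be a smooth radial function equal to $1$ for $|y|\le r$ and to $0$ for $|y|\ge r'$. Define $\chi=n_r^{-1}\sum\vartheta(y)y^1$, where the sum is over the lift of $\eta$. Then $\chi\in\mathcal W$, so $m\le\|e_1+\D\chi\|^2$ by Lemma \ref{lem:density}.

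On a triangular lattice, the field $e_1+\D\chi$ equals $(k_j/n_r)e_1$ at particle $j\ge0$, where $k_j\le2r+1$ counts the lifts of $j$ in the disc of radius $r$. As $\sum_jk_j=n_r$, its squared length is at most $C/r$. Fix $r$ so large that $C\rho_*/r<\delta$.

If the second part of (iii) failed, then for each $\delta'$ we would obtain a law of packings with density at least $\rho_*-\delta'$ and $\|e_1+\D\chi\|^2\ge\delta$. Laws of packings form a compact set, on which both quantities are continuous. Letting $\delta'\to0$ gives a contradiction.
\end{proof}

\section{Proof of the Phase Separation Theorem}\label{sec:mips}

We fix $\pe>0$ and $\bar\rho\in(0,\rho_*)$, and consider a stationary limit point, which solves \eqref{eq:1d}. Throughout, $D_e\le1$. We write $\mu=\log z$, so that $\Pi_x=D_e\rho\,\mu_x$.

\subsection{Pressure bounds}

\begin{lemma}\label{lem:pressure}
For a.e.~$t$, the activity $z(t,\cdot)$ is continuous and strictly positive on $[0,1]$. Moreover, for all $r>0$,
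\[
E\int_0^1\frac{\Pi_x^2}{\rho}\d x\le C,\qquad\mathrm{Prob}\Big(\sup_x\Pi>r\Big)\le Ce^{-cr}.
\]
\end{lemma}

\begin{proof}
We use the chain rule for displacement convex energies \cite[\S10.1.2, \S10.4]{AGS}. Let $\beta$ be convex with growth $\rho\log\rho$, and let $\ell=\rho\beta'-\beta$. If $\ell(\rho)\in W^{1,1}$ for a.e.~$t$ and $(J^2+\ell(\rho)_x^2)/\rho$ is integrable, then $\int\beta(\rho)\d x$ is absolutely continuous in time, with derivative $\int J\,\ell(\rho)_x/\rho\d x$.

Let $\phi\ge0$ be a bounded Borel function of $z$. Apply the chain rule with $\mathrm d\ell=(1+\phi)\d\Pi$ and with $\mathrm d\ell=\mathrm d\Pi$, and subtract. By stationarity, $E\int\phi J\Pi_x/\rho=0$. As $J=\pe\,p-\Pi_x$ and $|p|\le\rho$, it follows that
\[
E\int\phi\,\frac{\Pi_x^2}\rho\le\pe^2E\int\phi\rho,\qquad E\int\phi\,|\Pi_x|\le\pe\,E\int\phi\rho .
\]
The choice $\phi=1$ gives the first bound. Letting $\phi\uparrow1/z$ gives $E\int_{\{z>0\}}\mu_x^2<\infty$. Since $\sqrt z\in H^1$ is not identically zero, it has no zeros.

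By Proposition \ref{prop:coeff}(i), $\min_x\Pi\le D_eP(\bar\rho)\le C$. For $r\ge C$, the choice $\phi=1_{\Pi>r}$ therefore gives
\[
E\big(\sup_x\Pi-r\big)_+\le\pe\,\bar\rho\;\mathrm{Prob}\big(\sup_x\Pi>r\big).
\]
This differential inequality in $r$ yields the exponential tail.
\end{proof}

Choose $R(D_e)$ such that $\mathcal P(R(D_e))\ge D_e^{-2}$ for all $\gamma$. We define $\gamma_0(D_e)$ so that, for $\gamma\ge\gamma_0$, Proposition \ref{prop:coeff}(iii) holds with $R=R(D_e)$ and every $\delta=1/i$, $1\le i\le1/D_e$. We assume $\gamma\ge\gamma_0$ from now on. Call a time \emph{good} if $\sup_xz\le R(D_e)$, and \emph{bad} otherwise. At a bad time $\sup_x\Pi\ge1/D_e$, and we always have $\rho\le\Pi/D_e$. Lemma \ref{lem:pressure} thus gives
\begin{equation}\label{eq:bad}
E\Big[\big(1+\sup_x\rho\big)^31_{\rm bad}\Big]\le CD_e^{-4}e^{-c/D_e},\qquad\text{and hence}\qquad E\int_0^1\rho^3\d x\le C .
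\end{equation}

\subsection{Mass coordinates}

Define
\[
\s(t,x)=\int_0^x\rho,\qquad A(t,x)=-\pe\int_0^xp,\qquad\text{so that}\qquad\s_t=-J,\quad A_t+A=\pe\,S .
\]
For a.e.~$t$, the map $\s(t,\cdot)$ is bi-Lipschitz from $[0,1]$ onto $[0,\bar\rho]$. We use it to regard functions of $x$ as functions of the mass coordinate $s$. Let $a(t,s)$ be the function $A$ in this coordinate. It is $\pe$-Lipschitz in $s$, and $a(t,0)=0$. Also let
\[
Z(t,s)=\int_0^1\big(s-\s(t,x)\big)_+\d x-\frac{s^2}{2\rho_*}.
\]
Differentiating, and using $J=\pe\,p-\Pi_x$, we find
\begin{equation}\label{eq:Z}
\begin{gathered}
Z_{ss}=\frac1\rho-\frac1{\rho_*},\qquad Z(t,0)=Z_s(t,0)=0,\qquad Z_s(t,\bar\rho)=1-\frac{\bar\rho}{\rho_*},\\
Z_t=\Pi(t,0)-\Pi(t,s)-a(t,s).
\end{gathered}
\end{equation}
Thus $Z_s$ is the free length between the left wall and the material point $s$.

\begin{lemma}\label{lem:mono}
We have $a_t+a=\pe\,K$ in the variables $(t,s)$. For a.e.~$t_1<t_2$ in a bounded interval,
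\begin{equation}\label{eq:mono}
E\int_0^{\bar\rho}\big(e^{t_1}a(t_1,s)-e^{t_2}a(t_2,s)\big)_+\d s\le C\sqrt{D_e}.
\end{equation}
\end{lemma}

\begin{proof}
\step1{Mollification} Extend $\rho,p,\lambda$ evenly and $\s,A,J,S$ oddly across the walls. A subscript $\delta$ denotes convolution in $x$ with $\zeta_\delta=e^{-|x|/\delta}/(2\delta)$, except that $q_\delta:=p_\delta/\rho_\delta$ and $K_\delta:=S_\delta-q_\delta J_\delta$. For $\phi\in C_c^\infty(0,\bar\rho)$,
\[
\frac{\mathrm d}{\mathrm dt}\int_0^1\phi(\s_\delta)A_\delta\rho_\delta\d x=\int_0^1\phi(\s_\delta)\,(\pe\,K_\delta-A_\delta)\,\rho_\delta\d x .
\]
Let $\Lambda=\int|\lambda_x|\d\theta$. Then $z(y)|q(y)-q(x)|\le2|\int_x^y\Lambda|$, and $\rho\le z$. We insert this in
\[
\rho_\delta\,\partial_xq_\delta(x)=\int\zeta_\delta'(x-y)\rho(y)\big(q(y)-q(x)\big)\d y-\partial_x\rho_\delta\,\big(q_\delta(x)-q(x)\big).
\]
It follows that $|\partial_xq_\delta|\le C\Lambda_\delta/\rho_\delta$, and that $\partial_xq_\delta\to q_x$ almost everywhere. By Jensen's inequality, $|K_\delta|(\rho_\delta+|\partial_xq_\delta|)$ is at most a constant times the mollification of $\rho^3+(\Lambda^2+S^2+J^2)/\rho$, which is integrable. This justifies the limits $\delta\to0$, here and below, and proves the first claim.

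\step2{A minimum principle} We argue as in the proof of the Aleksandrov--Krylov maximum principle. For $\kappa>0$, define
\[
b(t,s_0)=\min_x\Big(e^tA_\delta(t,x)+\frac{(\s_\delta(t,x)-s_0)^2}{2\kappa}\Big).
\]
At a minimiser, the function $\Xi=\s_\delta-\kappa e^t\pe\,q_\delta$ satisfies $\Xi=s_0$ and $\Xi_x\ge0$. For $s_0$ in $I=[C\kappa,\bar\rho-C\kappa]$, the minimisers lie in $[0,1]$. For a.e.~$t$, the derivative $b_t$ may be computed at a minimiser, and it equals $e^t\pe\,K_\delta$. By the area formula,
\[
\int_I(b_t)_-\d s_0\le e^t\pe\int_0^1(K_\delta)_-\,\big(\rho_\delta-\kappa e^t\pe\,\partial_xq_\delta\big)_+\d x .
\]
We integrate in time and let $\delta\to0$. By \eqref{eq:1d}, $K_-\le D_e\rho\,(q_x)_+$, and the second factor vanishes unless $q_x\le C\rho/\kappa$. So the limiting integrand is at most $CD_e\rho^3/\kappa$. The limit of $b$ is within $C\kappa$ of $e^ta$. By \eqref{eq:bad}, the left-hand side of \eqref{eq:mono} is at most $C(\kappa+D_e/\kappa)$, and we take $\kappa=\sqrt{D_e}$.
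\end{proof}

\subsection{The limit of strong activity}

Take any sequence $D_e\to0$, with $\gamma\ge\gamma_0(D_e)$, and any corresponding stationary limit points. We index them by $n$, and pass to subsequences without comment.

\begin{lemma}\label{lem:limit}
The pair $(Z^n,a^n)$ converges in law, locally uniformly on $\RR\times[0,\bar\rho]$, to a time-stationary process $(Z,a)$. With $\sigma(t)=\max\{s:Z(t,s)=0\}$, the following hold almost surely.
\begin{enumerate}
\item[(i)] $Z$ is non-decreasing in $s$, $Z(t,0)=a(t,0)=0$, $a$ is bounded, and $e^ta$ is non-decreasing in $t$.
\item[(ii)] $\partial_t(e^ta)\in L^2_{\rm loc}$, and it vanishes a.e.~on $\{s<\sigma(t)\}$.
\item[(iii)] $Z_t\in L^2_{\rm loc}(\RR;H^1(0,\bar\rho))$. For a.e.~$t$, we have $Z_t=0$ on $[0,\sigma(t)]$, and
\begin{equation}\label{eq:key}
Z_t(t,s)\le a(t,\sigma(t))-a(t,s)\qquad\text{for all }s .
\end{equation}
\end{enumerate}
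\end{lemma}

\begin{proof}
\step1{Compactness} Both functions are bounded and Lipschitz in $s$, uniformly in $n$. We use $L^2$ and $L^1$ spaces with respect to probability, mass and bounded time intervals. By Lemma \ref{lem:pressure}, $\Pi^n$ and $\Pi^n_s$ are bounded in $L^2$, and hence so is $Z_t^n$. By Lemma \ref{lem:diss} and \eqref{eq:bad}, $1_{\rm good}K^n/\sqrt{m^n}$ is bounded in $L^2$, $1_{\rm good}m^n$ is bounded, and $1_{\rm bad}K^n\to0$ in $L^1$. With Lemma \ref{lem:mono}, this gives tightness.

By Skorokhod's theorem we may assume that $(Z^n,a^n)$ converges almost surely. We may also assume that $\Pi^n\rightharpoonup\Pi\ge0$ and $1_{\rm good}K^n\rightharpoonup K$ weakly in $L^2$, and that almost every time is good for all large $n$. The equations for $Z_t$ and $a_t$ pass to the limit, and \eqref{eq:mono} gives the monotonicity of $e^ta$.

\step2{The jammed layer} Fix a time which is good for all large $n$. Then $Z^n_{ss}\ge-o(1)$. So the measures $Z^n_{ss}\d s$ converge to a non-negative measure on $[0,\bar\rho]$, of mass $1-\bar\rho/\rho_*>0$. The leftmost point of its support is $\sigma(t)$. This completes (i).

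On $[0,\sigma(t))$ we have $\rho^n\to\rho_*$ in measure. Hence $m^n\to0$ in measure there, by Proposition \ref{prop:coeff}(iii). Writing $K^n=\sqrt{m^n}\,(K^n/\sqrt{m^n})$, we get $K=0$ on $\{s<\sigma(t)\}$. This proves (ii).

\step3{The pressure vanishes at the edge} For each neighbourhood of $\sigma(t)$ there is $r>0$ such that, for large $n$, it contains points where $\rho^n\le\rho_*-r$. By Proposition \ref{prop:coeff}(i), $\Pi^n\to0$ at these points. Thus
\[
\Pi^n(t,\sigma(t))=o(1)\,\big(1+\|\Pi^n(t)\|_{H^1}\big),
\]
which tends to zero in $L^1$. Evaluation at $\sigma(t)$ is linear and continuous on $H^1$, so $\Pi(t,\sigma(t))=0$.

Finally, $Z\ge0$, and $t\mapsto Z(t,\cdot)$ is differentiable in $C([0,\bar\rho])$ at a.e.~time. At such a time, $Z_t=0$ wherever $Z=0$. Evaluating \eqref{eq:Z} at $s=\sigma(t)$ gives $\Pi(t,0)=a(t,\sigma(t))$. Then \eqref{eq:key} follows from $\Pi\ge0$.
\end{proof}

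\begin{prop}[Vanishing of the swim force]\label{prop:zero}
Almost surely, $a\equiv0$.
\end{prop}

\begin{proof}
Write $b=e^ta$. As $b$ is non-decreasing and tends to zero as $t\to-\infty$, we have $a\ge0$. Fix $t_0$, and suppose that $l:=b(t_0,\sigma(t_0))>0$. For $t\ge t_0$, let
\[
r(t)=\min\{s:\,b(t,s)\ge l\}.
\]
Then $r$ is non-increasing, $0<r(t)\le\sigma(t_0)$, and $b(t,r(t))=l$.

\step1{The point $r(t)$ stays in the jammed layer} For a.e.~$t$, we have $Z_t(t,r(t))\le0$. Indeed, if $r(t)\le\sigma(t)$, this quantity vanishes. If $r(t)>\sigma(t)$, then $a(t,\sigma(t))\le a(t,r(t))$ by the definition of $r$, and \eqref{eq:key} applies.

Let $(t_i)$ be a partition of $[t_0,t]$. Since $Z$ is non-decreasing in $s$,
\[
Z(t_{i+1},r(t_{i+1}))\le Z(t_i,r(t_i))+\int_{t_i}^{t_{i+1}}Z_t(t',r(t_i))\d t' .
\]
We sum over $i$ and refine the partition. The function $r$ has at most countably many jumps, so dominated convergence gives $Z(t,r(t))\le Z(t_0,r(t_0))=0$. Hence $r(t)\le\sigma(t)$ for all $t\ge t_0$.

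\step2{The layer is never eroded} If $s<r(t)$, then $s<\sigma(t')$ for all $t'\in[t_0,t]$. By Lemma \ref{lem:limit}(ii) and continuity, $b(t,s)=b(t_0,s)$ for all $s\le r(t)$. In particular $b(t_0,r(t))=l$, so $r(t)=r(t_0)$. Consequently
\[
a(t,s)=e^{t_0-t}a(t_0,s)\qquad\text{for all }t\ge t_0\text{ and }s\le r(t_0).
\]

\step3{Stationarity} There is thus a rational $s$ with $a(t_0,s)>0$ and $a(t,s)\to0$ as $t\to\infty$. By Poincar\'e recurrence, this event has probability zero. So, almost surely, $a(t,\sigma(t))=0$ for a.e.~$t$. Now \eqref{eq:key} reads $a\le-Z_t$. Integrating in time and taking expectations gives $Ea\le0$, whence $a\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mips}]
It suffices to show that the expectation in the theorem tends to zero along the sequence above. We omit the index $n$.

\step1{The dissipation vanishes} By stationarity, $\pe\,ES=EA$. Lemma \ref{lem:diss} and Proposition \ref{prop:zero} give
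\[
E\,\mathcal I\le E\int_0^1A\d x\le E\sup_sa\to0 .
\]

\step2{Intermediate activities are excluded} By \eqref{eq:1d}, $D_e\mu_x=\pe\,q-J/\rho$ and $D_eq_x=\pe\,\varsigma-K/m$. For a compactly supported smooth function $\phi\ge0$ of $\mu$, we therefore have
\[
D_e\,\partial_x(q\phi)=\pe\,(\phi\,\varsigma+\phi'q^2)-\phi\,\frac Km-\phi'q\,\frac J\rho .
\]
We integrate over $[0,1]$. The boundary terms are $O(D_e)$. On the support of $\phi$, both $m$ and $\rho$ are bounded below, by Proposition \ref{prop:coeff}(ii). So Step 1 gives $E\int(\phi\,\varsigma+\phi'q^2)\d x\to0$.

Given $R$ and $r>0$, choose $\phi$ with $\phi\ge1$ and $\phi'\ge1$ on $[-R,R]$, and $\phi'\ge-r$ everywhere. Since $r$ is arbitrary and $\varsigma+q^2=\int\cos^2\theta\,g\d\theta$, we obtain
\[
E\int_{\{|\mu|\le R\}}\int\cos^2\theta\,f\d\theta\d x\to0 .
\]
Each orientation is uniformly distributed under the invariant measure. So the expected mass with $|\cos\theta|<r$ is at most $Cr$. It follows that $E\int_{\{|\mu|\le R\}}\rho\d x\to0$. As $\rho\ge c_R$ on this set, $E|\{|\mu|\le R\}|\to0$.

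\step3{Conclusion} Where $\mu<-R$, we have $\rho\le e^{-R}$. Where $\mu>R$, we have $\rho\ge\rho_*-o_R(1)$ by Proposition \ref{prop:coeff}(i). At good times $\rho\le\rho_*+o(1)$, and bad times are negligible by \eqref{eq:bad}. Letting $R\to\infty$ proves the first assertion.

If $\pe=0$, then $w=0$ under the invariant measure. By \eqref{eq:gradlambda}, $z$ is constant in $x$. Since the Gibbs state is unique, $\rho\equiv\bar\rho$.
\end{proof}

\appendix
\section{Approximation Lemma}\label{sec:app}

The averaging of boundary terms below is in the spirit of \cite{Varadhan2}. This is the only place where we use $k\le3$.

\begin{proof}[Proof of Lemma \ref{lem:density}]
By truncation and the chain rule, we may assume that $G$ is bounded. We write $E=E_\nu$.

\step1{Conditional expectations} Let $\mathcal F_R$ be generated by the points in $B_R$, and let $G_R=E[G|\mathcal F_R]$. Let $E_R^y$ and $\mathrm{Cov}_R^y$ denote conditional expectation and covariance given $\mathcal F_R$, under the probability measure proportional to $e^{-U(y,\cdot)}\nu$. Put $\hat G_R(y)=E_R^y[G(\cdot\cup y)]$. By \eqref{eq:GNZ},
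\begin{equation}\label{eq:GR}
G_R(\eta\cup y)=G_R(\eta)+1_{B_R}(y)\big(\hat G_R(y)-G_R(\eta)\big).
\end{equation}
Moreover, $\hat G_R$ is locally $H^1$ on all of $\EE$, with
\[
\nabla\hat G_R(y)=E_R^y[\D_1G(y,\cdot)]-\mathrm{Cov}_R^y\big(G(\cdot\cup y),\nabla_yU(y,\cdot)\big).
\]
The covariance vanishes for $y\in B_{R-2}$.

Let $\mathcal S_R=B_{R+2}\setminus B_{R-2}$ and $\Delta_R(y)=E_R^y|(G_{R+4}-G_R)(\cdot\cup y)|$. For $y\in\mathcal S_R$, the function $U(y,\cdot)$ is $\mathcal F_{R+4}$-measurable, while $G_R(\cdot\cup y)$ is $\mathcal F_R$-measurable. By the tower property, the covariance is at most $C\Delta_R(y)$. Likewise, $|\hat G_R(y)-G_R|\le\Delta_R(y)$ on $\mathcal S_R\setminus B_R$. Since $|\mathcal S_R|\le CR^2$, the equation \eqref{eq:GNZ} and the exponential moment of $\eta(\mathcal S_R)$ give
\[
E\int_{\mathcal S_R}\Delta_R^2\d y\le CE\big[\eta(\mathcal S_R)(G_{R+4}-G_R)^2\big]\le CR^2E(G_{R+4}-G_R)^2+Ce^{-R}.
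\]
The trace inequality on $\mathcal S_R\setminus B_R$ yields
\[
E\int_{\partial B_R}|\hat G_R-G_R|^2\le CE\int_{\mathcal S_R}\big(\Delta_R^2+|\D_1G|^2\big)\d y .
\]

\step2{Averaging over the radius} Let $\mathsf A_\ell G=\ell^{-1}\int_\ell^{2\ell}G_R\d R$. By \eqref{eq:GR}, $\D_1\mathsf A_\ell G$ is the sum of three terms. The first is the average of $1_{B_R}(y)E_R^y[\D_1G(y,\cdot)]$. It converges to $\D_1G$ as $\ell\to\infty$, by martingale convergence and dominated convergence in $y$.

The other two terms come from the covariance and from the jump across $\partial B_R$. For each $y$, they involve only radii within distance $2$ of $|y|_k$. By orthogonality of martingale increments, their squared norms are at most
\[
\frac C{\ell^2}\int_\ell^{2\ell}E\int_{\mathcal S_R}\big(\Delta_R^2+|\D_1G|^2\big)\d y\d R\le CE(G-G_\ell)^2+\frac C{\ell^2}\to0 .
\]

\step3{Averaging over the centre} For a smooth probability density $\zeta$ of compact support, let $G^\ell=\int\zeta(x)T_x\mathsf A_\ell T_{-x}G\d x$. This function is bounded and local, and $\D_1G^\ell\to\D_1G$ by Step 2. Since $\int\nabla\zeta=0$,
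\[
\D_0G^\ell=\int\zeta\,T_x\mathsf A_\ell T_{-x}\D_0G\d x-\int\nabla\zeta\;T_x\mathsf A_\ell T_{-x}G\d x\to\D_0G .
\]

\step4{Smoothing} It remains to treat a bounded $G\in\mathcal W$ which depends only on $B_R$. Let $\vartheta\in C_c^\infty(\EE)$ be non-negative and equal to $1$ on $B_{R+2}$, and let $\kappa\in C_c^\infty(\RR)$ equal $1$ near $0$. With $\kappa_M=\kappa(M^{-1}\sum_j\vartheta(y_j))$, we have $\D(\kappa_MG)\to\D G$ as $M\to\infty$.

For each $n$, the law of the points in $B_{R+2}$ has a density on $B_{R+2}^n$ bounded above and below. So $G$ is an $H^1$ function of these $n$ points, and $\D_0G=-\sum_j\nabla_jG$. Let $G^\delta$ be obtained by mollifying in each particle position. Then $\kappa_MG^\delta\in\mathcal T$. As only finitely many values of $n$ occur, $\D(\kappa_MG^\delta)\to\D(\kappa_MG)$ as $\delta\to0$.
\end{proof}

\end{document}
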